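\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

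\title{Covering Numbers of the Finite Classical Groups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The covering number of a finite nonabelian simple group $\Gamma$ is the least $k$ such that $S^k=\Gamma$ for every nontrivial conjugacy class $S$. The problem of determining it goes back to the 1985 volume of Arad and Herzog. We solve it for all finite simple classical groups of sufficiently large dimension, over every finite field. For example, the covering number of $\PSU_n(q)$ is $n+1$ if $\gcd(n,q+1)=1$, and $n$ otherwise. We also obtain the sharp form, for groups of Lie type, of the diameter theorem of Liebeck and Shalev (Annals Math., 2001): for every nontrivial normal set $S$, the least $k$ with $S^k=\Gamma$ is $2\log|\Gamma|/\log|S|+O(1)$.
\end{abstract}

\section{Introduction}

Every nontrivial conjugacy class $S$ of a finite nonabelian simple group $\Gamma$ has a power equal to $\Gamma$. Write $\cn(S)$ for the least $k$ with $S^k=\Gamma$. The \emph{covering number} $\cn(\Gamma)$ is the maximum of $\cn(S)$ over these classes.

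The problem of computing $\cn(\Gamma)$ goes back to the volume of Arad and Herzog~\cite{AH}. That volume contains Dvir's theorem that $\cn(A_n)=\lfloor n/2\rfloor$ for $n\ge6$, and the value $3$ for $\PSL_2(q)$ and the Suzuki groups. Zisser~\cite{Zi} treated the sporadic groups, and Orevkov~\cite{Or} the groups $\PSU_3(q)$. Lev~\cite{Lev} proved that $\cn(\PSL_n(q))=n$ for $n,q\ge4$, and Cooke~\cite{Co} has recently studied the linear groups over arbitrary fields. For unitary, symplectic and orthogonal groups of unbounded rank, the best results we know determine $\cn(\Gamma)$ only up to a constant factor. They are due to Ellers, Gordeev and Herzog~\cite{EGH} and to Lawther and Liebeck~\cite{LL}.

\paragraph{Exact covering numbers.}
Our main result settles the problem in large rank.

\begin{theorem}\label{thm:main}
There is an absolute constant $N$ such that the following table holds for all $n\ge N$ and all prime powers $q$.
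\[
\begin{array}{l|l}
\Gamma&\cn(\Gamma)\\ \hline
\PSL_n(q)&n\\
\PSU_n(q)&n\text{ if }\gcd(n,q+1)>1,\quad n+1\text{ otherwise}\\
\PSp_n(q)&n\text{ if $q$ is even},\quad n+1\text{ otherwise}\\
\Omega_n(q),\ nq\text{ odd}&n-1\\
\mathrm P\Omega^{\eta}_n(q),\ n\text{ even},\ \eta=\pm1&
 n/2\text{ if $q$ is even or }q^{n/2}\equiv\eta\ (\mathrm{mod}\ 4),\quad n/2+1\text{ otherwise}
\end{array}
\]
\end{theorem}

We claim no novelty for the first row, which the proof gives along with the others. We do not compute $N$, and we do not obtain exact values in small rank.

The maximum is attained by classes such as transvections, reflections and root elements. For several of these individual classes, shortest factorizations have long been studied; see for instance~\cite{Di,Ca,EM,El}. To prove Theorem~\ref{thm:main} one must also bound $\cn(S)$ for all other classes, without losing a large constant factor.

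\paragraph{The sharp constant in the Liebeck--Shalev theorem.}
A union of conjugacy classes is called a \emph{normal set}, and it is \emph{nontrivial} if it contains a nonidentity element. Liebeck and Shalev~\cite{LS} proved that such a set satisfies $\cn(S)\le c\log|\Gamma|/\log|S|$ for an absolute constant $c$. For groups of Lie type we determine $\cn(S)$ up to an additive constant. Recall that the \emph{support} $\supp(g)$ of a matrix, or of its image modulo scalars, is the least codimension of an eigenspace over $\overline{\F}_q$.

\begin{theorem}\label{thm:normal}
Let $\Gamma$ be a finite simple group of Lie type and $S\subseteq\Gamma$ a nontrivial normal set. Then $\cn(S)$ and the diameter of the Cayley graph of $\Gamma$ with respect to $S$ both equal
\[
2\,\frac{\log|\Gamma|}{\log|S|}+O(1).
\]
If $\Gamma$ is classical of dimension $n$ and $s$ is the largest support of an element of $S$, they also equal $n/s+O(1)$. The implied constants are absolute.
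\end{theorem}

\paragraph{Products of distinct normal sets.}
Mar\'oti and Pyber~\cite{MP}, extending a theorem of Rodgers and Saxl~\cite{RS} on linear groups, showed that normal sets with $\prod|S_i|\ge|\Gamma|^c$ have product $\Gamma$, for a large absolute $c$. For small sets the correct exponent is $2$.

\begin{theorem}\label{thm:mixed}
There is an absolute constant $C$ such that, if $S_1,\dots,S_t$ are nontrivial normal sets in a finite simple group $\Gamma$ of Lie type and
\[
\prod_{i=1}^t|S_i|\ \ge\ |\Gamma|^2\,\max_i|S_i|^C,
\]
then $S_1\cdots S_t=\Gamma$.
\end{theorem}

By Theorem~\ref{thm:normal}, the exponent $2$ cannot be lowered. Nor can the last factor be omitted. In $\SL_n(2)$, one class of irreducible elements and $n-1$ copies of the class of transvections have $\prod|S_i|=|\Gamma|^{3-o(1)}$, and their product misses the identity.

\paragraph{Proof strategy.}
We start from the cancellation argument of Sheinfeld~\cite[Section~5]{Sh}. To show that an element of small support lies in $SS^{-1}$ for a large class $S\subseteq\GL_n(2)$, he discards blocks of $S$ one at a time. Each block is chosen so that a measure of degeneracy does not get worse. He stops when the dimension is proportional to the support, where general character bounds suffice. In our problem the classes have small support and the target is large, so we remove blocks from the target instead.

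Some such reduction is needed. At a transvection, the character of $\SL_n(2)$ of degree $2^n-2$ has ratio close to $1/2$. A termwise estimate of the Frobenius sum that is uniform in the target therefore requires about $2n$ factors.

\begin{enumerate}
\item \emph{Removing blocks.} We encode the target by its Wall form~\cite{Wa}, so that factorizations correspond to block triangular bases. Given a class of support $s$, we split off one factor from that class and reduce the size of the form by $s$, while keeping the form far from those of scalar matrices. For linear groups and $s=1$, this resembles Sourour's factorization argument~\cite{So}.

\item \emph{Dimension proportional to the support.} When the form has size $O(s)$, we work in a classical subgroup of dimension $O(s)$. There the Larsen--Tiep character bound~\cite{LT} completes the factorization with $O(1)$ further factors. This proves Theorems~\ref{thm:normal} and~\ref{thm:mixed}.

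\item \emph{Changing the group.} For Theorem~\ref{thm:main} we cannot afford these extra factors. One form, however, represents elements of several classical groups of different dimensions, and a factorization in one group can be transferred to another. This is a version of Katz's middle convolution~\cite{Ka,DR}. We transfer the problem to a group of bounded dimension, where there are factors to spare. The same correspondence explains the unitary and orthogonal irregularities in the table.
\end{enumerate}

\section{Background and notation}

We first set up a notation that covers all four families, and then record the results that we quote.

\subsection{Classical groups}

A \emph{type} consists of a ring $K$, a sign $\eps$, and additive groups $\Lambda$ of square matrices over $K$, as follows.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&K&\eps&\Lambda&G&G'\\ \hline
\mathrm L&\F_q\times\F_q&1&Y^*=-Y&\GL_n(q)&\SL_n(q)\\
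\mathrm U&\F_{q^2}&1&Y^*=-Y&\GU_n(q)&\SU_n(q)\\
\mathrm{Sp}&\F_q&-1&\text{symmetric}&\Sp_n(q)&\Sp_n(q)\\
\mathrm O&\F_q&1&\text{alternating}&\mathrm O_n(q)&\Omega_n(q)
\end{array}
\]
The involution $a\mapsto\bar a$ of $K$ exchanges the coordinates in type L, is $a\mapsto a^q$ in type U, and is trivial otherwise. We put $Y^*=\bar Y^{\mathsf T}$. In type L, matrices and modules have two components over $\F_q$. Dimension and rank then mean the average over the two components.

We view a square matrix $B$ as the form $(v,w)\mapsto v^*Bw$. The matrices $P^*BP$, with $P$ invertible, are \emph{congruent} to $B$. We write $A\equiv A'$ if $A-A'\in\Lambda$. Always $Y\equiv\eps Y^*$, and $A\equiv A'$ implies $A+\eps A^*=A'+\eps A'^*$.

Fix an $n\times n$ matrix $Q$ for which $H=Q+\eps Q^*$ is invertible. Then
\[
G=G(Q)=\{g\in\GL_n(K):g^*Qg\equiv Q\}
\]
is the group in the table, acting in type L on the first component of $K^n$. Its scalars form the group $U=\{\lambda\in K:\lambda\bar\lambda=1\}$. Distinct elements of $U$ differ by a unit of $K$. We put $\res(g)=\rank(g-1)$ and call it the \emph{residue} of $g$.

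For $n\ge100$ we use the following standard facts~\cite{Ta}. The group $G'$ is quasisimple, and $\Gamma=G'/Z(G')$ embeds in $G/U$. The quotient $G/G'$ is abelian of order at most $q+1$, and each coset contains an element of residue at most $2$. An element of $\Gamma$ of support $s<n/2$ is the image of some $\mu g\in G'$ with $\mu\in U$ and $\res(g)=s$. Finally, some $h_0\in G'$ satisfies
\begin{equation}\label{eq:h0}
\res(\lambda h_0)=n\quad\text{for all }\lambda\in U,
\end{equation}
except in type O with $n$ odd, where we have only $\res(\lambda h_0)\ge n-1$. One may take for $h_0$ a sum of one or two irreducible blocks of Zsigmondy prime order, together with a fixed line in the exceptional case.

\subsection{Wall forms}

A \emph{datum of size $m$} for $G$ is a pair $(u,B)$, where $u$ is an $n\times m$ matrix, $B\in\GL_m(K)$, and $u^*Qu\equiv B$. It \emph{represents} the matrix
\[
X(u,B)=1-uB^{-1}u^*H.
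\]
We do not require $u$ to be injective. For $\lambda\in U$, put
\[
\sigma_B=-\eps B^{-1}B^*,\qquad D_\lambda(B)=\lambda B+\eps B^*,\qquad
\rho_\lambda(B)=\rank D_\lambda(B)=\rank(\sigma_B-\lambda).
\]
Let $\rho(B)=\min_{\lambda\in U}\rho_\lambda(B)$. Since $D_\lambda^*=\eps\bar\lambda D_\lambda$, the matrices $D_\lambda$ and $D_\lambda^*$ have the same image, and in type L the two components of $D_\lambda$ have the same rank.

The next lemma is essentially Wall's parametrization~\cite{Wa}.

\begin{lemma}\label{lem:wall}
Let $(u,B)$ be a datum of size $m$, and put $x=X(u,B)$.
\begin{enumerate}
\item[(a)] We have $x\in G$. Also $X(uP,P^*BP)=x$ for $P\in\GL_m(K)$, and $X(hu,B)=hxh^{-1}$ for $h\in G$.
\item[(b)] The product $X(u_1,B_1)X(u_2,B_2)$ is represented by
\[
\Bigl((u_1\ u_2),\ \mat{B_1}{u_1^*Hu_2}{0}{B_2}\Bigr).
\]
Every datum with a block upper triangular form arises in this way.
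\item[(c)] Every $g\in G$ is represented by a datum $(u_g,B_g)$ of size $\res(g)$ with $u_g$ injective. If $(w,B_g)$ is a datum with $w$ injective, then $X(w,B_g)\in g^G$.
\item[(d)] We have $xu=u\sigma_B$ and $\det x=(-\eps)^m\,\overline{\det B}/\det B$. For $1\ne\lambda\in U$,
\[
\rho_\lambda(B)=\rank(x-\lambda)+m-n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=B^{-1}u^*H$, so that $x=1-uZ$. Since $QuZ\equiv\eps Z^*u^*Q^*$,
\begin{equation}\label{eq:wall}
x^*Qx\equiv Q+Z^*(u^*Qu-B)Z.
\end{equation}
This gives $x\in G$. The rest of (a) and the formula in (b) follow by expansion. The last assertion of (b) holds because $u^*Hu=B+\eps B^*$.

For (c), write $1-g=uZ$ with $u$ injective and $Z$ surjective. The fixed space of $g$ is the orthogonal complement of $\im(g-1)$. So $\ker Z=\ker u^*H$, and $u^*H=BZ$ for an invertible $B$. Now \eqref{eq:wall} gives $u^*Qu\equiv B$. The conjugacy statement follows from (a) and Witt's extension theorem. In type L that theorem is the elementary fact that $\GL_n(q)$ is transitive on pairs consisting of an injection $\F_q^m\to\F_q^n$ and a surjection $\F_q^n\to\F_q^m$ with a given composite.

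Part (d) follows by comparing $1-x=uZ$ with $1-\sigma_B=Zu$.
\end{proof}

We call $B_g$ the \emph{Wall form} of $g$. In type O with $n\ge5$, the map
\begin{equation}\label{eq:spinor}
g\longmapsto\bigl(\res(g)\bmod2,\ \det B_g\bmod\text{squares}\bigr)
\end{equation}
is a homomorphism with kernel $G'$. Its components are the Dickson invariant and the spinor norm~\cite[Chapter~11]{Ta}.

A form $B$ is \emph{compatible with $(g,t)$} if it has size $t\res(g)$ and $\det B/(\det B_g)^t=c\bar c$ for some $c\in K$. In types L and U, a unit has the form $c\bar c$ exactly when the involution fixes it. In these types, a datum of size $t\res(g)$ therefore has a compatible form exactly when $\det X(u,B)=(\det g)^t$.

\subsection{Class sizes and quoted results}

\begin{lemma}\label{lem:size}
Let $2s\le n-2$.
\begin{enumerate}
\item[(a)] Fix an orthogonal sum $V_0$ of $s$ hyperbolic planes. Every $B\in\GL_s(K)$ is the Wall form of an element of $G$ that is trivial on $V_0^\perp$.
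\item[(b)] If $\res(g)=s$, then $g^G=g^{G'}$ and $|g^G|\ge|K|^{s(n-2s)}$.
\item[(c)] At most $32|K|^{ns}$ elements of $G$ have residue at most $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis with $Q\equiv\smat0{I_s}00\oplus Q_1$. For an $(n-2s)\times s$ matrix $z$, let $u_z$ have the row blocks $I_s$, $B-z^*Q_1z$ and $z$. Then $(u_z,B)$ is a datum with $u_z$ injective, and $z=0$ gives (a). The images of the $u_z$ are distinct, which gives the inequality in (b). By (a), the centralizer of $g$ contains the isometry group of a nondegenerate subspace of dimension at least $2$. This group maps onto $G/G'$, so $g^G=g^{G'}$.

There are at most $|K|^{nr+r^2}$ data of size $r$. An element of residue $r$ is represented by at least $|\GL_r(K)|\ge|K|^{r^2}/16$ of them. Summing over $r\le s$ gives (c).
\end{proof}

\begin{theorem}[Larsen--Tiep {\cite[Theorem~A and Section~6]{LT}}]\label{thm:LT}
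There is an absolute constant $0<\kappa\le1$ such that, for every finite quasisimple group $L$ of Lie type, every $\psi\in\Irr(L)$ and every $y\in L$,
\[
|\psi(y)|/\psi(1)\le\psi(1)^{-\kappa\log|y^L|/\log|L|}.
\]
If $L$ is classical of dimension $n$, then $\log|y^L|/\log|L|\ge\kappa\supp(y)/n$.
\end{theorem}

\begin{theorem}[Mar\'oti--Pyber~\cite{MP}]\label{thm:MP}
There is an absolute constant $c_0$ such that normal sets $S_1,\dots,S_t$ in a finite nonabelian simple group $\Gamma$ with $\prod|S_i|\ge|\Gamma|^{c_0}$ satisfy $S_1\cdots S_t=\Gamma$.
\end{theorem}

We also use that $G$ has $O(q^n)$ conjugacy classes~\cite{FG}. By~\cite{LaS}, the nontrivial irreducible characters of $G'$ have degree at least $q^{n/3}$ when $n\ge100$. In types L, U and Sp they have degree at least $(q-1)/2$ for all $n\ge2$.

\section{Character estimates}

This section contains two covering statements in which the number of factors is generous. Write $r_\chi(g)=\chi(g)/\chi(1)$. By Frobenius' formula, $x\in g_1^G\cdots g_t^G$ if and only if
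\begin{equation}\label{eq:frob}
\sum_{\chi\in\Irr(G)}\chi(1)\chi(x^{-1})\prod_ir_\chi(g_i)\ne0.
\end{equation}
Our elements need not lie in $G'$. To apply Theorem~\ref{thm:LT}, we use the identity
\begin{equation}\label{eq:square}
|r_\chi(g)|^2=\mathbb E_h\,r_\chi(gh),
\end{equation}
where $h$ is a uniformly random conjugate of $g^{-1}$, so that $gh\in G'$.

\begin{proposition}\label{prop:base}
There is an absolute integer $C_0$ with the following property. If $g_1,\dots,g_t\in G$ satisfy $1\le\res(g_i)\le n/100$ and $\sum\res(g_i)\ge C_0n$, then
\[
g_1^G\cdots g_t^G=g_1\cdots g_tG'.
\]
\end{proposition}

\begin{proof}
Let $\chi\in\Irr(G)$ be nonlinear. Its restriction to $G'$ is a sum of at most $q+1$ nontrivial irreducible characters of a common degree $e$. Thus $q^{n/3}\le e\le|K|^{n^2}$ and $\chi(1)\le e^2$.

Let $g$ have residue $s$ with $1\le s\le n/100$, and put $\alpha=e^{-\kappa s/(4n)}$. By Lemma~\ref{lem:size}, the probability $p$ that $\res(gh)\le s/2$ satisfies
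\[
p\le32|K|^{ns/2-s(n-2s)}\le|K|^{-ns/4}\le\min\{\alpha,1/2\}.
\]
Otherwise $s/2<\res(gh)\le2s$, and the same lemma gives $|(gh)^{G'}|\ge|K|^{ns/4}$. Theorem~\ref{thm:LT} then gives $|r_\chi(gh)|\le\alpha$. By \eqref{eq:square},
\[
|r_\chi(g)|^2\le(1-p)\alpha+p\le\min\{2\alpha,(1+\alpha)/2\}\le\alpha^{1/4}.
\]
For the last inequality, use the first term when $\alpha\le1/4$ and the second otherwise.

Hence the term of $\chi$ in \eqref{eq:frob} has absolute value at most $e^{4-\kappa C_0/32}$. There are $O(q^n)$ such terms, so their sum has absolute value less than $1$ when $C_0$ is large. For $x\in g_1\cdots g_tG'$, each linear character contributes $1$.
\end{proof}

Let $[g,G]$ be the normal subgroup generated by the commutators $[g,h]$ with $h\in G$. It equals $G'$ if $G'$ is quasisimple and $g$ is not scalar.

\begin{lemma}\label{lem:bounded}
For every $n_0$ there is $T$ such that, if $G$ has type L, U or Sp and dimension at most $n_0$, then $(g^G)^t=g^t[g,G]$ for all $g\in G$ and $t\ge T$.
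\end{lemma}

\begin{proof}
Only the inclusion $\supseteq$ needs proof. For $x\in g^t[g,G]$, the characters trivial on $[g,G]$ contribute $|G:[g,G]|$ to \eqref{eq:frob}. All other characters have $|r_\chi(g)|<1$. This proves the lemma for any finite set of groups.

We may therefore assume that $q$ is large and $g$ is not scalar, so that $[g,G]=G'$. Proper subgroups of $G'$ have index greater than $(q-1)/2$. In particular, $gh$ is scalar with probability at most $2n_0/(q-1)$. Theorem~\ref{thm:LT} and \eqref{eq:square} now give $|r_\chi(g)|\le q^{-\delta}$ for all nonlinear $\chi$, where $\delta>0$ depends only on $n_0$. Since $\sum\chi(1)^2\le q^{2n_0^2}$, any $T>2n_0^2/\delta$ works.
\end{proof}

\section{Removing blocks from a Wall form}

We first show that a form with large $\rho$ contains every small form, in a position that avoids two given submodules.

\begin{lemma}\label{lem:solve}
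Let $B\in\GL_m(K)$ satisfy $\rho(B)\ge100k$, where $k\ge1$, and let $A$ be a $k\times k$ matrix. Let $R_1,R_2\subseteq K^m$ be submodules of dimension at most $m/2$ in each component. Then there is an $m\times k$ matrix $P$ with $P^*BP=A$ such that $Pw\notin R_1\cup R_2$ for all $w\ne0$.
\end{lemma}

\begin{proof}
We claim that $(BL\ \ B^*L)$ is injective for some $m\times\ell$ matrix $L$ with $\ell\ge12k$. Suppose first that $K$ is a field. Choose a maximal subspace $W$ with $W\cap\sigma_BW=0$, and put $\ell=\dim W$ and $M=W+\sigma_BW$. By maximality, $\sigma_Bv\in M+Kv$ for every $v\notin M$. So on a complement of $M$, the map $\sigma_B$ agrees modulo $M$ with a scalar $\lambda\in K$. Hence $D=\lambda B+\eps B^*$ has rank at most $4\ell$. If $\lambda\in U$, then $\rho(B)\le4\ell$. If not, then $\bar\lambda D-\eps D^*=(\lambda\bar\lambda-1)B$ gives $m\le8\ell$. In both cases $\ell\ge12k$. In type L we argue in each component, where a nonzero scalar extends to an element of $U$ and the scalar $0$ gives $m\le4\ell$. This proves the claim.

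Let $P$ be uniformly random. Let $\theta$ be a nontrivial additive character of $\F_q$ composed with the trace $K\to\F_q$. For a $k\times k$ matrix $Y$, put $E_Y=\mathbb E\,\theta(\operatorname{tr}(YP^*BP))$. Expanding $|E_Y|^2$, as for a quadratic Gauss sum, gives
\[
|E_Y|^2\le\Pr\bigl(BPY+B^*PY^*=0\bigr).
\]
Let the row space of $Y$ have $q^j$ elements. For $P=LZ$, the matrix $BPY+B^*PY^*$ determines $ZY$. This linear function of $P$ therefore takes at least $q^{\ell j}$ values, and $|E_Y|\le q^{-6kj}$. There are at most $q^{3kj}$ matrices $Y$ with a given $j$. Fourier inversion yields
\begin{equation}\label{eq:equi}
\bigl|\,|K|^{k^2}\Pr(P^*BP=A)-1\bigr|\le\sum_{j\ge1}q^{-3kj}\le\tfrac17.
\end{equation}

Fix $w\ne0$, with $w_i\ne0$ say. By \eqref{eq:equi} for $k-1$, the columns of $P$ other than the $i$th satisfy their part of the equation with probability at most $\frac87|K|^{-(k-1)^2}$. Given these columns, $Pw\in R_1\cup R_2$ has probability at most $2q^{-m/2}$. Summing over $w$, the proportion of solutions that fail the avoidance condition is at most $3|K|^{3k}q^{-m/2}$. This is less than $1$, since $m\ge100k$.
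\end{proof}

\begin{proposition}\label{prop:peel}
Let $(u,B)$ be a datum of size $m\ge400s$ with $\rho(B)\ge100s$ and $\dim\ker u\le m/4$. Let $g\in G$ satisfy $1\le\res(g)\le s$. After a change of basis of $K^m$,
\[
u=(u_1\ u'),\qquad B=\mat{B_g}{*}{0}{B'},
\]
where $u_1$ is injective, $\rho(B')\ge100s$, and $\dim\ker u'\le\dim\ker u$. In particular, $X(u,B)\in g^G\,X(u',B')$.
\end{proposition}

\begin{proof}
Since $D_\lambda-D_\mu=(\lambda-\mu)B$, at most one $\lambda\in U$ has $\rho_\lambda(B)<m/2$. Let $D=D_\lambda(B)$ for this $\lambda$, and let $D=0$ if there is none. Apply Lemma~\ref{lem:solve} with $A=B_g$, $R_1=\ker u$ and $R_2=B^{-1}\im D$. Put $W=\{v:v^*BP=0\}$. Then $K^m=\im P\oplus W$, and this decomposition gives the required shape, with $u_1=uP$ injective and $B'=B|_W$.

It remains to bound $\rho(B')$. If $\rho_\mu(B)\ge m/2$, then $\rho_\mu(B')\ge m/2-2s\ge100s$. For the exceptional $\lambda$ we use $\im BP\cap\im D=0$. A vector $v$ in the radical of $D|_W$ has $Dv\in\im BP$, and hence $Dv=0$. Moreover $W+\ker D=K^m$, because its annihilator is $\im BP\cap\im D^*=0$. So $D|_W$ has the same rank as $D$, and $\rho_\lambda(B')=\rho_\lambda(B)$.
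\end{proof}

\section{Products of arbitrary classes}

We now remove blocks until Proposition~\ref{prop:base} can be applied in a subgroup.

\begin{proposition}\label{prop:residue}
There is an absolute integer $C_1\ge4000$ with the following property. Let $n\ge C_1s$, and let $g_1,\dots,g_t\in G$ satisfy $1\le\res(g_i)\le s$. If $x\in g_1\cdots g_tG'$ and
\[
\sum_i\res(g_i)\ge\res(x)+C_1s,
\]
then $x\in g_1^G\cdots g_t^G$.
\end{proposition}

\begin{proof}
Let $J=\smat II0I$ with blocks of size $100s$, so that $\rho(J)\ge100s$. By Lemma~\ref{lem:size}(a), $J$ is the Wall form of some $z\in G$. Multiplying the Wall data of $x$, $z$ and $z^{-1}$ gives a datum $(u,B)$ for $x$ of size $\res(x)+400s$, with $\dim\ker u\le400s$. Since $J$ is a diagonal block of $B$, we have $\rho(B)\ge100s$.

Apply Proposition~\ref{prop:peel} to $g_1,g_2,\dots$ in turn, as long as the size of the datum is at least $1600s$. We obtain $x\in g_1^G\cdots g_j^G\,y$, where
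\[
\res(y)<1600s,\qquad y\in g_{j+1}\cdots g_tG',\qquad \sum_{i>j}\res(g_i)\ge(C_1-400)s.
\]
Let $G_0\le G$ be the isometry group of a sum of $1600s$ hyperbolic planes, so that $G_0\cap G'=G_0'$. By Lemmas~\ref{lem:wall}(c) and~\ref{lem:size}(a), each of $y,g_{j+1},\dots,g_t$ has a conjugate in $G_0$. If $C_1\ge400+3200C_0$, then Proposition~\ref{prop:base} in $G_0$ gives $y\in g_{j+1}^G\cdots g_t^G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
If $\Gamma$ is classical of dimension $n$, let $s_i$ be the largest support in $S_i$, and let $s=\max s_i$. If $\Gamma$ is exceptional, or if $n<C_1s$, then $\max|S_i|\ge|\Gamma|^\delta$ for an absolute $\delta>0$. This holds in the first case because the rank is bounded, and in the second by Theorem~\ref{thm:LT}. Theorem~\ref{thm:MP} then applies once $C\ge c_0/\delta$.

Assume now that $n\ge C_1s$. Choose $\mu_ig_i\in G'$ above an element of $S_i$, with $\mu_i\in U$ and $\res(g_i)=s_i$. Distinct conjugates of $g_i$ remain distinct modulo scalars, so Lemma~\ref{lem:size} gives
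\begin{equation}\label{eq:sizes}
s_i(n-2s_i)\le\log_{|K|}|S_i|\le s_i(n+5).
\end{equation}
Also $2\log_{|K|}|\Gamma|=n^2+O(n)$. The hypothesis thus implies
\[
(n+5)\sum_is_i\ge n^2-O(n)+Cns/2.
\]
For large $C$ this gives $\sum s_i\ge n+C_1s$. Given $\gamma\in G'$, apply Proposition~\ref{prop:residue} to $x=(\mu_1\cdots\mu_t)^{-1}\gamma$. Since $g_i^G=g_i^{G'}$, the image of $\gamma$ lies in $S_1\cdots S_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
The diameter is at most $\cn(S)$, and Theorem~\ref{thm:mixed} gives $\cn(S)\le2\log|\Gamma|/\log|S|+C+1$. If $\Gamma$ is exceptional or $n<C_1s$, all quantities in the theorem are bounded. Otherwise \eqref{eq:sizes} gives $2\log|\Gamma|/\log|S|=n/s+O(1)$. A word of length $k$ in $S\cup S^{-1}$ is the image of an element of $G$ of residue at most $ks$. The element $h_0$ in \eqref{eq:h0} therefore shows that the diameter is at least $(n-1)/s$.
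\end{proof}

\section{Changing the group}

To remove the additive error, we compare factorizations in different groups. The comparison rests on a uniqueness statement.

\begin{lemma}\label{lem:unique}
Let $(v,B)$ and $(v',B')$ be data of the same size $m$ that represent the same $y\in G$, with $v$ and $v'$ surjective. In type Sp, assume also that
\begin{itemize}
\item $\det B/\det B'$ is a square, if $q$ is odd;
\item neither $B|_{\ker v}$ nor $B'|_{\ker v'}$ is alternating, if $q$ is even.
\end{itemize}
Then $B$ and $B'$ are congruent. Moreover, in type O we have $m\equiv\res(y)\pmod2$, and $\det B/\det B_y$ is a square.
\end{lemma}

\begin{proof}
The form $B|_{\ker v}$ lies in $\Lambda$, and $B+\eps B^*$ annihilates $\ker v$. Let $E$ be the restriction of $B$ to a complement of the radical of $B|_{\ker v}$ in $\ker v$. The left and right orthogonal complements of this subspace agree. So in a suitable basis,
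\[
v=(I_n\ 0\ 0),\qquad B=\mat AT{-\eps T^*}0\oplus E,
\]
where $A\equiv Q$, the matrix $T$ is injective, and $E\in\Lambda$ is invertible.

Let the columns of $w$ be a basis of $W=\ker T^*$. The upper left block of $B^{-1}$ is $w(w^*Aw)^{-1}w^*$, so $y=X(w,w^*Aw)$. Thus $W=\im(y-1)$, and $A|_W$ is the Wall form of $y$. In type O the matrix $E$ has even size and square determinant, and the last assertion follows.

Put $B'$ in the same shape. Since $y$ determines $W$, it determines $\im T$, and we may take $T'=T$. Then $\Delta=A'-A\in\Lambda$ vanishes on $W\times W$. The forms $E$ and $E'$ have the same size. They are congruent: this is automatic in types L, U and O, and follows from the extra hypothesis in type Sp.

The substitution $\smat10Z1$ replaces $A$ by $A+TZ-\eps(TZ)^*$ and changes nothing else. Here $TZ$ runs over all forms whose left kernel contains $W$. So we may add to $A$ any matrix $Y-\eps Y^*$ that vanishes on $W\times W$. Every element of $\Lambda$ has the form $Y-\eps Y^*$, except in type Sp with $q$ even, where only the alternating ones do.

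In that remaining case, $\Delta(a,a)=\phi(a)^2$ for a linear function $\phi$ that vanishes on $W$. Thus $\phi(a)=B(a,f)$ for a vector $f$ in the second block. Since $E$ is not alternating, we may assume it is an identity matrix. Let $e$ be one of its basis vectors. The substitution $a\mapsto a+\phi(a)e$ on the first block, together with $e\mapsto e+f$, adds the form $\phi(a)\phi(a')$ to $A$ and preserves the other blocks. This makes $\Delta$ alternating, and the previous paragraph applies.
\end{proof}

\subsection{The reduced group}

Let $B\in\GL_m(K)$ and $\lambda\in U$. Put $R=\ker D_\lambda(B)$ and $r=\rho_\lambda(B)$. Choose a unit $c$ and a new type $(K,\eps_0,\Lambda_0)$ as follows.
\begin{itemize}
\item In types L and U, keep the type and take $c$ with $c/\bar c=\lambda$. Take $c=1$ if $\lambda=1$.
\item If $K=\F_q$ with $q$ odd, take $c=1$ and $\eps_0=\eps\lambda$.
\item If $K=\F_q$ with $q$ even, then $\lambda=1$. Take $c=1$. Use type O if $B|_R$ is alternating, and type Sp otherwise.
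\end{itemize}
In each case $cB+\eps_0(cB)^*$ is a unit multiple of $D_\lambda(B)$, and $cB|_R\in\Lambda_0$. Let $Q_0$ be the restriction of $cB$ to a complement $K^r$ of $R$, and let $\pi$ be the projection onto it along $R$. Then $(\pi,cB)$ is a datum for $G_0=G(Q_0)$.

We call $G_0$ the \emph{reduced group} of $B$ at $\lambda$, and $y=X(\pi,cB)$ the \emph{reduced target}. By Lemma~\ref{lem:wall}(d), $y$ is the map induced by $\lambda^{-1}\sigma_B$ on $K^m/R$. We write $H_0=Q_0+\eps_0Q_0^*$.

\begin{lemma}\label{lem:transfer}
Let $(u,B)$ represent $x\in G$, with $B$ compatible with $(g,t)$. Suppose that the reduced target at $\lambda$ factors in $G_0$ as
\[
y=X(v_1,cB_g)\cdots X(v_t,cB_g),
\]
and that one of the following holds.
\begin{enumerate}
\item[(a)] $\lambda=1$, the $v_i$ are injective, and their images span $K^r$. If $G_0$ is symplectic and $q$ is even, the factors also generate $G_0$.
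\item[(b)] $\lambda\ne1$, and for each $i$ the images of the $v_j$ with $j\ne i$ span $K^r$.
\end{enumerate}
Then $x\in(g^G)^t$.
\end{lemma}

\begin{proof}
Multiplying the data gives a datum $(v,cB')$ for $y$. Here $v$ is surjective, and $B'$ is block upper triangular with $t$ diagonal blocks $B_g$.

Suppose that $G_0$ is symplectic and $q$ is even. If $B'|_{\ker v}$ were alternating, then $w\mapsto w^{\mathsf T}B'w$ would descend to a quadratic form on $K^r$ with polar form $H_0$. Each $(v_i,B_g)$ would be a datum for its orthogonal group, contradicting the generation hypothesis.

So Lemma~\ref{lem:unique} applies in $G_0$ in all cases, and $B$ is congruent to $B'$. We may assume that $B=B'$. Then $x=\prod_iX(u_i,B_g)$, and it remains to show that each $u_i$ is injective.

Let $w\in\ker u$ lie in the $i$th block. Then $D_1(B)w=0$. Recall that $D_\lambda(B)$ is a unit multiple of $v^*H_0v$. In case (a) this gives $v_iw=0$, so $w=0$. In case (b), triangularity shows that for $j\ne i$ at most one of $Bw$ and $B^*w$ has a nonzero $j$th block. Both blocks therefore vanish, and so $v_j^*H_0v_iw=0$ for all $j\ne i$. The spanning hypothesis gives $v_iw=0$, and hence $D_\lambda(B)w=0$. Since $D_\lambda-D_1$ is invertible, $w=0$.
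\end{proof}

\subsection{Factorizations with no spare factors}

\begin{proposition}\label{prop:exact}
For every integer $a\ge100$ there is $b$ with the following property. Let $g\in G$ have residue $s\ge1$. Let $(u,B)$ be a datum with $B$ compatible with $(g,t)$, and suppose that $\dim\ker u\le as$ and $\rho(B)\ge bs$. Then $X(u,B)\in(g^G)^t$.
\end{proposition}

We set aside a large block from $\Lambda$ before removing the other blocks. What remains is then large compared with its reduced group.

\begin{proof}
Put $z=24aC_0s$ and $b=2400aC_0$. Choose an invertible $E_0\in\Lambda$ of size $z$. Lemma~\ref{lem:solve} gives $P$ with $P^*BP=E_0$. With respect to $\ker(P^*B)\oplus\im P$,
\[
B=\mat{B'}{*}{0}{E_0},\qquad\rho(B')\ge\rho(B)-2z\ge100s.
\]
Use Proposition~\ref{prop:peel} to remove copies of $B_g$ from $B'$ as long as its size is at least $4as$. We are left with a datum whose form is
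\[
F=\mat{B''}{*}{0}{E_0},
\]
where $B''$ has size less than $4as$ and $\rho(B'')\ge100s$. The form $F$ is compatible with $(g,t')$, where $t'\ge24aC_0$ is the number of factors still to be found.

Since $D_1(E_0)=0$, the reduced group $G_0$ of $F$ at $\lambda=1$ has dimension $r$ with $100s\le r\le8as$. Let $y$ be the reduced target, and choose $g_0\in G_0$ with Wall form $B_g$. Compatibility gives $y\in g_0^{t'}G_0'$. In types L and U this follows from Lemma~\ref{lem:wall}(d), and in type O from \eqref{eq:spinor} and Lemma~\ref{lem:unique}.

Write $t'=t_1+t_2+t_3$ with each $t_j\ge8aC_0$. By Proposition~\ref{prop:base}, $(g_0^{G_0})^{t_j}=g_0^{t_j}G_0'$. By \eqref{eq:h0}, each of these cosets contains an element whose fixed space has dimension at most $3$. All orbits of $G_0$ on nonzero vectors have more than $|K|^6$ elements. So, after conjugating, we can choose $y_j\in g_0^{t_j}G_0'$ for $j=1,2$ with no common nonzero fixed vector. If $G_0$ is symplectic, we take $y_1,y_2$ to be a generating pair.

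Write $y=y_1y_2y_3$, and express each $y_j$ as a product of $t_j$ conjugates of $g_0$. The images of the resulting $v_i$ span a submodule containing $\im(y_1-1)+\im(y_2-1)=K^r$. Lemma~\ref{lem:transfer}(a) completes the proof.
\end{proof}

\section{The upper bounds in Theorem~\ref{thm:main}}

Let $t$ be the value in the table, and let $S$ be a nontrivial class of support $s$. We show that $S^t=\Gamma$ for large $n$. In this section, ``bounded'' means bounded independently of $n$ and $q$. For odd $q$ and even $n$, the congruence $q^{n/2}\equiv\eta\pmod4$ says that $-1\in\Omega_n^\eta(q)$.

The least possible support is $2$ in orthogonal groups of even dimension, and $1$ in the other groups. For any larger support, Theorem~\ref{thm:normal} gives $\cn(S)\le n/s+O(1)<t$. So assume that $s$ is minimal, and lift an element of $S$ to $\mu g\in G'$ with $\res(g)=s$.

Fix $\gamma\in G'$ and put $x=\mu^{-t}\gamma\in g^tG'$. It suffices to prove $x\in(g^G)^t$, and we are free to multiply $x$ by an element of $Z(G')$.

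\subsection{Reduction to nearly scalar targets}\label{sec:nearly}

Put $m=\res(x)$. We have $m\le ts$. For $\Omega_n(q)$ with $n$ odd this holds because $m$ is even, and in the other cases $ts\ge n$. If $ts-m\ge C_1s$, then Proposition~\ref{prop:residue} applies.

Otherwise represent $x$ by
\[
u=(u_x\ 0),\qquad B=B_x\oplus E,
\]
where $E\in\Lambda$ is invertible of size $ts-m$. In type O this size is even by \eqref{eq:spinor}, so $E$ exists. In types L, U and O, the form $B$ is compatible with $(g,t)$ because $x\in g^tG'$. In type Sp, compatibility is automatic for even $q$. For odd $q$ we have $t>m$, and we arrange it by choosing $\det E$.

Apply Proposition~\ref{prop:exact} with $a=C_1$. It finishes the proof unless $r=\rho_\lambda(B)<bs$ for some $\lambda\in U$. Since $\rho_1(B)\ge2m-n$ is large, $\lambda\ne1$. By Lemma~\ref{lem:wall}(d),
\begin{equation}\label{eq:r}
r=\rank(x-\lambda)+ts-n.
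\end{equation}
Thus $\lambda^{-1}x$ has bounded residue. If $\lambda\in Z(G')$, we replace $x$ by $\lambda^{-1}x$ and use Proposition~\ref{prop:residue}. This settles the symplectic groups, and the orthogonal groups with $q$ even or $-1\in G'$.

From now on $\lambda\notin Z(G')$. Let $G_0$, $y$ and $c$ come from the reduction of $B$ at $\lambda$. Then $G_0$ is $\GL_r(q)$, $\GU_r(q)$ or $\Sp_r(q)$, according as $G$ has type L, U or O. Since $D_\lambda(E)=(\lambda-1)E$, we have:
\begin{equation}\label{eq:eigen}
y\text{ acts as }\lambda^{-1}\text{ on a nondegenerate subspace of dimension }ts-m.
\end{equation}

\begin{lemma}\label{lem:criterion}
Let $(v,cB_g)$ be a datum for $G_0$ with $v$ nonzero in each component, and put $g_0=X(v,cB_g)$. For large $n$, each of the following implies $x\in(g^G)^t$.
\begin{enumerate}
\item[(i)] $y\in g_0^t[g_0,G_0]$.
\item[(ii)] $q\le3$, $cB_g\in\Lambda_0$, and $y$ lies in the normal closure of $g_0$.
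\end{enumerate}
\end{lemma}

\begin{proof}
The natural module of $G_0$ is irreducible, so the images of some $2r$ translates of $v$ span $K^r$. Use two such families for the first $4r$ factors. In case (i), Lemma~\ref{lem:bounded} completes them to a factorization of $y$ into $t$ conjugates of $g_0$. In case (ii) only finitely many groups $G_0$ occur, so boundedly many further conjugates suffice. The remaining factors can be taken to be $X(0,cB_g)=1$. In both cases Lemma~\ref{lem:transfer}(b) applies.
\end{proof}

\subsection{Linear and unitary groups}

Put $d=\det g$. By Lemma~\ref{lem:wall}(d), any $g_0=X(v,cB_g)$ has determinant $d/\lambda$, and $\det y=(d/\lambda)^t$. Also $cB_g\in\Lambda_0$ exactly when $d=\lambda$.

\emph{The case $r=0$.} By \eqref{eq:r}, $t=n$ and $x=\lambda$, so we must show that $1\in S^n$. We have $d\ne1$, since $\lambda\notin G'$. Hence the scalar $d$ is a product of $n$ diagonal conjugates of $g$, as required.

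\emph{The case $r=1$.} If $d\ne\lambda$, there is a datum with $v$ a unit, and $y=g_0^t$. So (i) holds. Suppose that $d=\lambda$, so that $y=1$. In type L, let the $v_i$ alternate between $(1,0)$ and $(0,1)\in K$. All factors then equal $1$, and Lemma~\ref{lem:transfer}(b) applies. In type U with $t=n+1$, equation \eqref{eq:r} gives $x=\lambda$. Taking determinants gives $\lambda^n=\lambda^{n+1}$, a contradiction. In type U with $t=n$, multiply $x$ by a nontrivial $\zeta\in Z(G')$ and repeat Section~\ref{sec:nearly}. Either the proof ends there, or we arrive at $r=1$ with the eigenvalue $\zeta\lambda\ne d$.

\emph{The case $r\ge2$.} A hyperbolic plane provides an injective $v$. Then $g_0$ is not scalar and $y\in g_0^tG_0'$. So (i) holds whenever $[g_0,G_0]=G_0'$, and in particular when $G_0'$ is quasisimple. In type L we have $q\ge3$, since $\lambda\ne1$. This leaves four groups.

Suppose that $G_0$ is $\GL_2(3)$ or $\GU_2(3)$. Then $G_0/Z(G_0)\cong S_4$ and $G_0'\cong\SL_2(3)$. We have $[g_0,G_0]=G_0'$ unless $g_0$ maps into the normal four-group. That happens only in type U with $d=-\lambda$, and then $[g_0,G_0]=Q_8$. If $n$ were even, then $d=\mu^{-n}=\pm1$, so $\lambda=\pm1\in Z(G')$. Hence $n$ is odd, $t=n+1$, and $g_0^t=1$. By \eqref{eq:eigen}, $y$ lies in $\GU_1(3)\times\GU_1(3)$. So $y$ is a $2$-element of $G_0'$ and lies in $Q_8$. Thus (i) holds.

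Suppose that $G_0$ is $\GU_2(2)=3\wr2$ or $\GU_3(2)=3^{1+2}{:}\SL_2(3)$. Since $\lambda\notin Z(G')$, we have $3\nmid n$ and $t=n+1$. By \eqref{eq:eigen}, $y\in\GU_{r-1}(2)\times\GU_1(2)$, so the order of $y$ is not divisible by $4$.
\begin{itemize}
\item If $d=\lambda$, then $g_0$ is a transvection and $y\in G_0'$. The transvections generate $\SU_2(2)$ when $r=2$, and the subgroup $3^{1+2}{:}2$ of $\SU_3(2)=3^{1+2}{:}Q_8$ when $r=3$. In both cases this group contains $y$, so (ii) holds.
\item If $d\ne\lambda$ and $r=2$, then $g_0$ and $y$ are diagonal, and $[g_0,G_0]$ is the group of diagonal matrices of determinant $1$. So (i) holds.
\item If $d\ne\lambda$ and $r=3$, then $g_0$ maps to an element of order $3$ in $\SL_2(3)$. So $[g_0,G_0]$ maps onto $Q_8$. Being normal, it then contains $3^{1+2}$ and equals $G_0'$. Again (i) holds.
\end{itemize}

\subsection{Orthogonal groups}

Here $q$ is odd, $\lambda=-1\notin G'$, $c=1$ and $G_0=\Sp_r(q)$.

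Suppose that $B_g$ is symmetric, as it always is when $s=1$. We may assume that it is diagonal. If $r=0$, then Lemma~\ref{lem:transfer}(b) applies with all $v_i=0$. Otherwise take $v$ with exactly one nonzero column. Then $g_0$ is a transvection, and its normal closure is $G_0$. So (i) holds if $G_0$ is quasisimple, and (ii) holds for $\Sp_2(3)$.

Suppose that $B_g$ is not symmetric. Then $s=2$, $t=n/2+1$, and $r=\rank(x+1)+2$. There is a datum $(v,B_g)$ in which $\im v$ is a hyperbolic plane. If $r\ge4$, then $g_0$ is not scalar and (i) holds. If $r=2$, then $x=-1$, and $y=-1$ by \eqref{eq:eigen}. As $x\notin G'$, we have $g\notin G'$, so $\det B_g$ is a nonsquare. Hence
\[
2-\operatorname{tr}g_0=\det(1-g_0)=(\det v)^2\det H_0/\det B_g
\]
is a nonsquare, and $g_0\ne\pm1$. For $q>3$ this gives (i). For $q=3$ it gives $\operatorname{tr}g_0=0$, so $g_0^t[g_0,G_0]=Q_8$ contains $y$. This completes the proof of the upper bounds.\qed

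\section{Obstructions to shorter coverings}

To finish the proof of Theorem~\ref{thm:main}, we exhibit in each case a class $S$ with $S^{t-1}\ne\Gamma$. By a \emph{root element} of an orthogonal group we mean an element whose Wall form is alternating of size $2$. It lies in $G'$ by \eqref{eq:spinor}.

\paragraph{The residue obstruction.}
A product of $n-1$ transvections, or of $n/2-1$ root elements, has a nonzero fixed vector. It is therefore not a scalar multiple of the element $h_0$ in \eqref{eq:h0}. This gives the lower bound $n$ in types L, U and Sp, and $n/2$ for orthogonal groups of even dimension.

For $\Omega_n(q)$ with $n$ odd, choose a reflection $g$ with $-g\in\Omega_n(q)$, and let $S$ be the class of $-g$. If $1\in S^{n-2}$, then $-1$ is a product of $n-2$ reflections. This is impossible, since $\res(-1)=n$.

\paragraph{Unitary groups with $\gcd(n,q+1)=1$.}
Take $1\ne\lambda\in U$, an element $g$ of residue $1$ and determinant $\lambda$, and $\mu\in U$ with $\mu^n=\lambda^{-1}$. Let $S$ be the class of $\mu g$ in $\Gamma=\SU_n(q)$. Suppose that $S^n$ contains a transvection $\tau$. Then $\lambda\tau=X(u,B)$, where $B$ is triangular of size $n$ with diagonal entries $B_g$. The matrix $D=D_\lambda(B)$ has zero diagonal, and it has rank $1$ by Lemma~\ref{lem:wall}(d). But $D^*=\bar\lambda D$, so any nonzero entry of $D$ gives a nonzero principal $2\times2$ minor. This contradiction shows that $S^n\ne\Gamma$.

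\paragraph{Symplectic groups with $q$ odd.}
Here we use the familiar discriminant obstruction for products of conjugate transvections; compare~\cite{El}. If $x$ is a product of $n$ conjugates of a transvection $g$, then
\[
\det(1-x)=(\det u)^2\det H/(\det B_g)^n
\]
is a square, possibly zero. Now take $x=\smat A{-I}I0\in\Sp_n(q)$, where $A=\smat\alpha\beta\beta{-\alpha}\oplus0$ has size $n/2$. Then
\[
\det(1-x)=\det(1+x)=2^{n/2-2}(4-\alpha^2-\beta^2).
\]
Every element of $\F_q$ is a sum of two squares, so this can be made a nonsquare. Then neither $x$ nor $-x$ is such a product.

\paragraph{Orthogonal groups with $n$ even, $q$ odd and $-1\notin\Omega_n^\eta(q)$.}
Let $h$ generate $\mathrm{SO}_2^-(q)$ on an anisotropic plane and act trivially on its orthogonal complement. It has order $q+1\ge4$ and nontrivial spinor norm. So $x=-h$ lies in $\Gamma=G'$, and $x-1$ is invertible.

Suppose that $x$ is a product of $n/2$ root elements. Then $x=X(u,B)$, where $B$ is block triangular of size $n$ with alternating $2\times2$ diagonal blocks $B_i$. The matrix $u$ is invertible, so $\sigma_B$ is similar to $x$. Hence the reduced group of $B$ at $-1$ is $\Sp_2(q)$, and the reduced target $y$ has order $q+1$.

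On the other hand, Lemma~\ref{lem:wall}(b) gives $y=\prod_iX(v_i,B_i)$. Here $v_i^{\mathsf T}H_0v_i=B_i-B_i^{\mathsf T}=2B_i$, so $v_i$ is invertible and $X(v_i,B_i)=-1$. Thus $y=\pm1$, a contradiction. This proves Theorem~\ref{thm:main}.\qed

\end{document}
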